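\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Infinite staircases in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fibonacci staircase of McDuff and Schlenk occurs, without stabilization, in the ellipsoid embedding problem for the ball of every dimension. For $1\le t\le 8/3$, the optimal size of a ball containing a symplectic image of $E(1,t,\dots,t,t^2)$ is independent of the dimension. The same holds for all $t\ge1$ outside two very short intervals. The proof rests on a Lefschetz principle, which carries sharp obstructions from a surface section of a polarized manifold to the manifold itself. It also gives infinite staircases for quadrics of every dimension, for the Grassmannian $\mathrm{Gr}(2,5)$, and for other non-toric Fano manifolds.
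\end{abstract}

\maketitle

\section{Introduction}

McDuff and Schlenk \cite{MSch} determined when a four-dimensional ellipsoid embeds symplectically into a ball. Their answer contains an \emph{infinite staircase}: a sequence of distinct obstructions, each optimal on its own interval of eccentricities. Staircases have since been found for many other four-dimensional targets \cite{FM,CGHMP,CV,MPW}. Algebraic geometry accounts for much of this. The steps come from rational cuspidal curves \cite{MSi2}, and Chaidez and Wormleighton \cite{CW} used Newton--Okounkov bodies to obtain sharp embedding results for non-toric rational surfaces.

\vspace{3pt}

These results depend on embedded contact homology or Seiberg--Witten theory, which have no counterpart in higher dimensions. There is also much more flexibility there \cite{Gu,BH11,BH13}. For ball packings of a ball of dimension at least six, only volume and Gromov's two-ball theorem obstruct. This was conjectured by Siegel and Yao \cite{SY} and recently proved by OpenAI \cite{OAI}. The Fibonacci staircase is known to survive multiplication of both domain and target by $\C^N$, by work of Cristofaro-Gardiner and Hind \cite{CGH} following Hind and Kerman \cite{HK}. That argument needs longer and longer extra axes as one climbs the stairs, so it gives only finitely many steps for ellipsoids of bounded eccentricity.

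\vspace{3pt}

In this paper we show that the entire staircase is nevertheless present in every dimension, for a compact family of ellipsoids and with the ball itself as target. We know of no earlier infinite staircase for a compact target of dimension greater than four.

\subsection{Ellipsoid embedding functions}
For $\ba=(a_1,\dots,a_n)\in\R^n_{>0}$ and a symplectic $2n$-manifold $(X,\omega)$, put
\[
E(\ba)=\Big\{z\in\C^n:\sum_i\frac{\pi|z_i|^2}{a_i}\le1\Big\},\qquad
c_X(\ba)=\inf\{\lambda:E(\ba)\hookrightarrow(X,\lambda\omega)\},
\]
where the arrow denotes a symplectic embedding. The order of the $a_i$ is immaterial. When $n=2$ we write $f_X(a)=c_X(1,a)$. Let $B^{2n}=E(1,\dots,1)$, and let $f=f_{B^4}$ be the McDuff--Schlenk function. A \emph{polarized manifold} $(Y,A)$ is a smooth complex projective variety with an ample divisor. We give it a K\"ahler form in which a curve $Z$ has area $A\cdot Z$.

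\subsection{The Fibonacci staircase in higher dimensions}
Our first main result is the following.

\begin{ithm}[\S\ref{sec:ball}]\label{thm:ball}
Let $n\ge3$ and $a\ge1$, and assume that $a$ is not within $10^{-4}$ of $\frac{57}{8}$ or $\frac{107}{15}$. If $\sqrt a\le b_i\le f(a)$ for $i=3,\dots,n$, then
\[
c_{B^{2n}}(1,a,b_3,\dots,b_n)=c_{\pr^n}(1,a,b_3,\dots,b_n)=f(a).
\]
\end{ithm}

\noindent Take $a=t^2$ and $b_i=t$. The volume bound is then $t$ in every dimension. Let $\tau$ be the golden ratio, and let
\[
t_0,t_1,t_2,t_3,\ldots=1,\ 2,\ \tfrac52,\ \tfrac{13}5,\ldots\longrightarrow\tau^2
\]
be the ratios of consecutive odd-index Fibonacci numbers. Inserting the formula for $f$ from \cite{MSch} gives the staircase.

\begin{icor}\label{cor:stairs}
For every $n\ge 2$, $k\ge0$ and $t_k\le t\le t_{k+1}$,
\[
c_{B^{2n}}(1,t,\dots,t,t^2)=\min\{t^2/t_k,\ t_{k+1}\}.
\]
In particular, for $t<\tau^2$ the volume bound is attained exactly at the points $t_k$.
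\end{icor}

\noindent Buse and Hind \cite{BH11} showed that an embedding of ellipsoids persists when the same axis is added to domain and target. Thm.~\ref{thm:ball} gives a converse.

\begin{icor}\label{cor:cancel}
Suppose $a=\beta/\alpha$ is as in Thm.~\ref{thm:ball}. Then
\[
c_{B^{2n}}(\alpha,\beta,1,\dots,1)\le1\quad\Longleftrightarrow\quad c_{B^4}(\alpha,\beta)\le1 .
\]
\end{icor}

\begin{proof}
The implication from right to left is Prop.~\ref{prop:susp}(b). If the left side holds, then $\alpha\beta\le1$ by volume. If the right side also failed, we would have $\sqrt{\alpha\beta}\le1<c_{B^4}(\alpha,\beta)$. After rescaling, Thm.~\ref{thm:ball} would give $c_{B^{2n}}(\alpha,\beta,1,\dots,1)=c_{B^4}(\alpha,\beta)>1$.
\end{proof}

\subsection{Sharp obstructions via surface sections}
Our second main result is the general principle behind Thm.~\ref{thm:ball}. Let $(Y,A)$ be a polarized manifold of complex dimension $n\ge3$. A \emph{surface section of degrees} $d_3,\dots,d_n$ is a surface
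\[
S=H_3\cap\dots\cap H_n,\qquad H_i\in|d_iA|,
\]
such that each scheme $H_j\cap\dots\cap H_n$ is smooth of the expected dimension. We polarize $S$ by $A$, and set $V=(A|_S)^2$ and $P=-K_S\cdot A|_S$.

\begin{ithm}[Lefschetz principle, \S\ref{sec:lef}]\label{thm:lef}
Suppose that $S$ contains an irreducible anticanonical curve with a node. Let $a\ge1$ be a rational number such that
\[
\lambda:=f_S(a)>\max\Big\{\sqrt{a/V},\ \frac{1+a}{P}\Big\}.
\]
Then there are coprime integers $p,q\ge1$ and a rational curve $C\subset S$, of degree $d=A\cdot C$, with
\[
C^2=pq-1,\qquad -K_S\cdot C=p+q,\qquad \lambda=\min\{p,qa\}/d,
\]
such that
\[
c_Y(1,a,b_3,\dots,b_n)=\lambda\qquad\text{whenever}\qquad
\frac{\lambda}{d_i+1/d}\le b_i\le\frac{\lambda}{d_i}\quad\text{for all }i.
\]
\end{ithm}

The embeddings needed here come from a known suspension construction, so the content is the obstruction. The curve $C$ moves in $Y$, since the normal bundle of $H_i$ has degree $d_id$ on it. We make it rigid by asking for contact of order $d_id+1$ with $H_i$ at its cusp. This order grows with $d$, and it is the reason that axes $b_i$ of bounded length suffice for all the steps. On a suitable toric blowup of $Y$, the curve acquires normal bundle $\mO(-1)^{n-1}$. A nef divisor on that blowup forces every stable map in the same class to be an embedded sphere of the same kind. The Gromov--Witten invariant is therefore positive.

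\vspace{3pt}

Several ingredients come from earlier work. Toric blowups were applied to ellipsoid embeddings by McDuff \cite{McD}. Curves with prescribed contact to several local divisors, and their use as obstructions, are due to McDuff and Siegel \cite{MSi1}. The use of a nodal anticanonical curve to find cuspidal curves goes back to Orevkov \cite{Or} and is developed in \cite{DHKRS,MSi2}. The new step is the nonvanishing result in Thm.~\ref{thm:lift}, together with the fact that the resulting bounds are sharp.

\subsection{Applications to non-toric targets}
Consider the following manifolds. Projective spaces and quadrics are polarized by the hyperplane class, and the others by $A=-K_Y/(n-1)$. In each case $A$ is very ample and a general surface section is a del Pezzo surface.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c|c|c}
$Y$ & $d_3,\dots,d_n$ & $K_S^2$ & $V$ & $a_0$\\ \hline
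$\pr^n$ & $1,\dots,1$ & $9$ & $1$ & $(7+3\sqrt5)/2$\\
$\pr^n$ & $2,1,\dots,1$ & $8$ & $2$ & $3+2\sqrt2$\\
the quadric $Q^n\subset\pr^{n+1}$ & $1,\dots,1$ & $8$ & $2$ & $3+2\sqrt2$\\
$\pr^3$ blown up at a point & $1$ & $7$ & $7$ & $(5+\sqrt{21})/2$\\
$\mathrm{Fl}(\C^3)$, $(\pr^1)^3$, $\pr^2\times\pr^2$ & $1,\dots,1$ & $6$ & $6$ & $2+\sqrt3$\\
$\mathrm{Gr}(2,5)$ and its smooth linear sections & $1,\dots,1$ & $5$ & $5$ & $(3+\sqrt5)/2$
\end{tabular}
\end{center}

\begin{ithm}[\S\ref{sec:fano}]\label{thm:fano}
Let $Y$ be a manifold in the table with $n\ge3$, and put $\sigma(a)=\sqrt{a/V}$. Then
\[
c_Y\Big(1,a,\frac{\sigma(a)}{d_3},\dots,\frac{\sigma(a)}{d_n}\Big)=f_S(a)\qquad\text{for }1\le a\le a_0 .
\]
This function of $a$ is an infinite staircase accumulating at $a_0$.
\end{ithm}

\noindent Thus $\pr^n$ has two different staircases once $n\ge3$: the Fibonacci staircase, and the Pell staircase of Frenkel and M\"uller \cite{FM}.

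\subsection{Future directions}
We record two questions that our method leaves open.

\begin{remark}[The two intervals]
Near $a=\frac{57}8$ and $a=\frac{107}{15}$, the function $f$ is governed by curves of degrees $48$ and $64$. Each would need one more order of contact than the index allows; see Table~\ref{tab}. We do not know whether Thm.~\ref{thm:ball} holds there.
\end{remark}

\begin{remark}[Shorter axes]
We do not compute $c_{B^{2n}}$ on all ellipsoids. For a step of degree $d$, our obstruction stops being sharp or stops applying once some $b_i$ drops below $\lambda d/(d+1)$. It would be interesting to know what replaces the high steps in that range.
\end{remark}

\section{Algebraic preliminaries}\label{sec:alg}
This section sets up weighted multiplicities and the blowups that compute them. Fix a polarized manifold $(Y,A)$ of dimension $n\ge2$, a point $o\in Y$, and holomorphic coordinates $w_1,\dots,w_n$ centered at $o$. Curves are reduced and irreducible.

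\subsection{Weighted multiplicities}
For $\ba\in\Q^n_{>0}$ let
\[
\varphi_\ba(v)=\min_i a_iv_i .
\]
A branch of a curve at $o$ has an \emph{order vector} $(\ord w_1,\dots,\ord w_n)$, some of whose entries may be infinite.

\begin{definition}
The \emph{weighted multiplicity} $m_\ba(Z)$ of a curve $Z\subset Y$ is the sum of $\varphi_\ba$ over the order vectors of its branches at $o$. We set
\[
\rho_Y(\ba)=\sup_Z\frac{m_\ba(Z)}{A\cdot Z},
\]
and call a curve \emph{tight} if it attains this supremum.
\end{definition}

\noindent The number $\rho_Y(\ba)$ is the reciprocal of a weighted Seshadri constant. It depends on the coordinates.

\subsection{Toric blowups}
Call a fan $\Sigma$ \emph{admissible} if it is a nontrivial smooth subdivision of the orthant $\R^n_{\ge0}$, contains every proper face of the orthant, and carries a strictly concave piecewise linear function. Its toric variety maps to $\C^n$, isomorphically away from the origin. Using the coordinates $w$, we obtain a smooth projective variety and a birational morphism
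\[
\pi\colon Y_\Sigma\to Y .
\]
The exceptional divisors $D_v$ are indexed by the \emph{inner rays}, meaning the primitive ray generators $v$ other than the basis vectors $e_i$. We write $\wt Z$ for the strict transform of $Z$.

If $\psi$ is linear on each cone of $\Sigma$ and vanishes on all $e_i$, put $E_\psi=\sum_v\psi(v)D_v$. By the toric criteria for nefness and ampleness \cite[Ch.~6--7]{CLS},
\begin{equation}\label{eq:concave}
\psi\text{ concave}\quad\Longrightarrow\quad E_\psi\cdot Z\le0\ \text{ for every curve $Z$ contracted by $\pi$.}
\end{equation}
If $\psi$ is strictly concave, then $-E_\psi$ is $\pi$-ample and the inequality is strict.

We say that $\Sigma$ is \emph{adapted} to $\ba$ if $\varphi_\ba$ is linear on its cones, and then we write $F_\ba=E_{\varphi_\ba}$. For integral $\ba$, the ideal $(w_1^{a_1},\dots,w_n^{a_n})$ pulls back to $\mO(-F_\ba)$. Hence
\begin{equation}\label{eq:mult}
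F_\ba\cdot\wt Z=m_\ba(Z)\qquad\text{for every curve }Z\subset Y,
\end{equation}
and $F_\ba^2=-a_1a_2$ when $n=2$. By \eqref{eq:concave} and \eqref{eq:mult}, $\rho_Y(\ba)$ is the least $\lambda$ for which $\lambda\pi^*A-F_\ba$ is nef.

Any admissible fan can be made adapted to finitely many given vectors $\ba$. First cut its cones along the domains of linearity of the functions $\varphi_\ba$. Then take a projective toric resolution that leaves smooth cones unchanged \cite[Thm.~11.1.9]{CLS}. This process keeps every cone on which all the $\varphi_\ba$ were already linear. In particular it keeps the proper faces of the orthant, where they vanish.

\vspace{3pt}

The next lemma extends a toric blowup of a surface to the ambient space, with control on the normal bundle of the strict transform.

\begin{lemma}\label{lem:fan}
Let $\Sigma_0$ be an admissible fan in $\R^2$. For each inner ray $v=(p,q)$, choose integers $k_3(v),\dots,k_n(v)\ge\min\{p,q\}$, and put $\hat v=(p,q,k_3(v),\dots,k_n(v))$. Put $\hat e_1=e_1$ and $\hat e_2=e_2$. Let $\mathcal W\subset\Q^n_{>0}$ be a finite set such that, for each $\ba\in\mathcal W$, the fan $\Sigma_0$ is adapted to $(a_1,a_2)$ and
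\begin{equation}\label{eq:high}
a_ik_i(v)\ge\varphi_{(a_1,a_2)}(v)\qquad\text{for all inner $v$ and all }i\ge3 .
\end{equation}
Then there is an admissible fan $\Sigma$ in $\R^n$, adapted to every $\ba\in\mathcal W$, whose maximal cones containing $e_3,\dots,e_n$ are exactly
\begin{equation}\label{eq:cones}
\langle\hat v,\hat v',e_3,\dots,e_n\rangle,\qquad v,v'\text{ adjacent rays of }\Sigma_0 .
\end{equation}
\end{lemma}

\begin{proof}
The fan $\Sigma_0$ is obtained from the quadrant by inserting $(1,1)$ and then repeatedly inserting the sum of two adjacent rays. Take the star subdivision of $\R^n_{\ge0}$ at $(1,\dots,1)$. Follow each later insertion in $\Sigma_0$ by the star subdivision of the corresponding two-dimensional cone. This produces the cones \eqref{eq:cones} with $\min\{p,q\}$ in place of each $k_i(v)$.

The star subdivision of $\langle\hat v,e_i\rangle$, for $v$ inner and $i\ge3$, replaces $\hat v$ by $\hat v+e_i$ in the list \eqref{eq:cones}. By repeating this we reach the prescribed values $k_i(v)$. Every cone we have subdivided meets the interior of the orthant, so the resulting fan is admissible.

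By \eqref{eq:high}, on each cone \eqref{eq:cones} the function $\varphi_\ba$ equals $\varphi_{(a_1,a_2)}$ of the first two coordinates, and so is linear. These cones therefore survive when we make the fan adapted to $\mathcal W$. They cover a neighborhood, in the orthant, of the relative interior of $\langle e_3,\dots,e_n\rangle$. Hence no other maximal cone contains that face.
\end{proof}

\subsection{Tight curves at an anticanonical node}
For a curve $Z$ on a surface $S$ with a toric blowup $S_{\Sigma_0}$, we write
\[
n_v(Z)=D_v\cdot\wt Z,\qquad \theta(Z)=\sum_v n_v(Z)\,v\in\Z_{\ge0}^2 .
\]

\begin{lemma}\label{lem:node}
Let $(S,A)$ be a polarized surface, and let $B\in|-K_S|$ be a curve with a node at $o$. Use coordinates in which $B=\{w_1w_2=0\}$. Let $\Sigma_0$ be adapted to $(1,a)$, and suppose that
\[
\rho:=\rho_S(1,a)>\max\Big\{\sqrt{a/A^2},\ \frac{1+a}{A\cdot B}\Big\}.
\]
Then the set of tight curves is finite and nonempty. For each tight curve $Z$, the curve $\wt Z$ is a $(-1)$-curve and $\sum_vn_v(Z)=1$. If $\theta(Z)=(p,q)$, then $Z^2=pq-1$ and $-K_S\cdot Z=p+q$.
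\end{lemma}

\begin{proof}
Write $F=F_{(1,a)}$ and $m=m_{(1,a)}$. For a rational number $\rho'$ slightly less than $\rho$, the class $\rho'\pi^*A-F$ has positive square and meets $\pi^*A$ positively. So a multiple of it is effective. Every curve with $m(Z)>\rho'A\cdot Z$ gives a component of that effective divisor. There are thus finitely many such curves, which proves the first claim.

The class $\rho\pi^*A-F$ has positive square and is orthogonal to $\wt Z$ when $Z$ is tight. By the Hodge index theorem, $\wt Z^2\le-1$. Since $m(B)=1+a$, the curve $B$ is not tight. We have only blown up nodes of the anticanonical divisor, so
\[
-K_{S_{\Sigma_0}}=\wt B+\sum_vD_v .
\]
Also $\sum_vn_v(Z)\ge1$, because $m(Z)>0$. Adjunction gives
\[
-2\le 2p_a(\wt Z)-2=\wt Z^2-\wt B\cdot\wt Z-\sum_vn_v(Z)\le-2 .
\]
Hence $\wt Z$ is a $(-1)$-curve that misses $\wt B$ and meets the exceptional locus once, transversally, on some $D_{(p,q)}$. So $Z$ meets $B$ only at $o$, where it has a single branch with order vector $(p,q)$. It follows that $B\cdot Z=p+q$ and $Z^2=\wt Z^2+pq$.
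\end{proof}

\section{Symplectic embeddings}\label{sec:symp}
Here we collect three links between $c_Y$ and algebraic geometry. All are known in closely related forms, and we include the short arguments. The function $c_Y$ is monotone in each variable and homogeneous of degree one, so it is continuous. It satisfies the volume bound
\begin{equation}\label{eq:vol}
c_Y(\ba)^n\ge a_1\cdots a_n/A^n .
\end{equation}

\subsection{Suspension}
The following construction is due to Biran, Opshtein and Buse--Hind \cite{Bir,Op,BH11,BH13}. It is the symplectic counterpart of the fact that a Newton--Okounkov body of $(Y,A)$, for a flag starting with $H\in|dA|$, is a cone of height $1/d$ over a body of $(H,A)$.

\begin{prop}\label{prop:susp}
Let $\ba\in\R^{n-1}_{>0}$.
\begin{itemize}
\item[(a)] If $H\in|dA|$ is smooth and $c_H(\ba)\le\lambda$, then $c_Y(\ba,\lambda/d)\le\lambda$.
\item[(b)] If $c_{B^{2n-2}}(\ba)\le\lambda$, then $c_{B^{2n}}(\ba,\lambda)\le\lambda$.
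\end{itemize}
\end{prop}

\begin{proof}
By scaling and continuity, we may assume that $\lambda=1$ and that $E(\ba)$ embeds. By \cite[Thm.~1.A]{Bir}, $Y$ contains the open disc bundle over $H$ with form $\omega_H+\mathrm d(\mu\gamma)$. Here $\mu\in[0,1/d)$ is the area coordinate on the fibers, and $\gamma$ is a connection form with $\mathrm d\gamma=-d\cdot\omega_H$.

Over the embedded ellipsoid we can trivialize the bundle so that $\gamma=\mathrm d\phi-d\cdot\ell$, where $\phi\in\R/\Z$ and $\ell$ is the standard radial primitive on $\C^{n-1}$. The form becomes
\[
\mathrm d\big((1-d\cdot\mu)\,\ell+\mu\,\mathrm d\phi\big).
\]
The map $(z,\mu,\phi)\mapsto(\sqrt{1-d\cdot\mu}\,z,\mu,\phi)$ identifies this part of the bundle symplectically with $E(\ba,1/d)$ minus a boundary circle. This proves (a).

The same map exhibits $B^{2n}$ minus a circle as such a bundle over $B^{2n-2}$, with $d=1$. The argument above then proves (b).
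\end{proof}

\subsection{Embeddings from nef classes}
For balls the next statement is due to McDuff and Polterovich \cite{MP}. See \cite{EV,Ev} for ellipsoids.

\begin{prop}\label{prop:nef}
For $\ba\in\Q^n_{>0}$ and any coordinates, $c_Y(\ba)\le\rho_Y(\ba)$.
\end{prop}

\begin{proof}
Scale $\ba$ to be integral. Fix a rational $\lambda>\rho_Y(\ba)$ and a number $0<s<1$. Choose an adapted fan and a rational strictly concave $\psi_0$. For small rational $\eta>0$, the class $\lambda\pi^*A-F_\ba-\eta E_{\psi_0}$ is ample.

The sections of a very ample multiple define a current on $Y$ in the class $\lambda A$ that is a K\"ahler form away from $o$. Since $E_{\psi_0}$ is effective, this current equals $\frac i{2\pi}\partial\bar\partial u$ on a coordinate ball, with
\[
u\le\log h+O(1),\qquad h=\sum_i|w_i|^{2a_i}.
\]
For $0<\delta\le1$ put $g_\delta=s\log(\delta+h)+|w|^2-R$. Choose $R$ so that $g_\delta<u-1$ near the boundary of the ball for all $\delta$. Since $s<1$, there is an $r>0$, independent of $\delta$, such that $g_\delta>u+1$ on $U=\{h\le r\}$. Replacing $u$ by a regularized maximum of $u$ and $g_\delta$ gives a K\"ahler form in the class $\lambda A$ that is torus invariant on $U$. Its moment map there is
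\[
\mu_i=\frac{s\,a_i|w_i|^{2a_i}}{\delta+h}+|w_i|^2 .
\]
The action-angle coordinates embed $U$ symplectically in $\C^n$. On $\partial U$ we have $\sum\mu_i/a_i\ge sr/(\delta+r)$. For small $\delta$, the image of $U$ therefore contains $E(s^2\ba)$. Now let $s\to1$ and $\lambda\to\rho_Y(\ba)$.
\end{proof}

\subsection{Obstructions from rigid spheres}
Let $\xi\ne0$ be a second homology class of a closed symplectic $2n$-manifold, with $c_1(\xi)=3-n$. The genus zero Gromov--Witten invariant $\GW(\xi)$, with no marked points, has the following standard properties \cite{FO,LT}.
\begin{itemize}
\item It is unchanged by deformations of the symplectic form.
\item It vanishes unless $\xi$ has positive area.
\item If the manifold is K\"ahler, and every genus zero stable map of class $\xi$ is an embedded sphere with normal bundle $\mO(-1)^{n-1}$, then it is the number of these spheres.
\end{itemize}
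For $n\le3$ no virtual techniques are needed \cite{MSal}.

\begin{prop}\label{prop:gw}
Let $\Sigma$ be adapted to $\ba$, and let $\xi\in H_2(Y_\Sigma;\Z)$ be a class as above with $\GW(\xi)\ne0$. Then
\[
c_Y(\ba)\,(\pi^*A\cdot\xi)\ge F_\ba\cdot\xi .
\]
\end{prop}

\begin{proof}
Let $\lambda>c_Y(\ba)$. After multiplying the coordinates by a constant, we can choose a K\"ahler form $\omega$ in the class $\lambda A$ that is standard in these coordinates near $o$. There is a symplectic embedding $\iota\colon E(\ba)\to(Y,\omega)$. After composing with a Hamiltonian diffeomorphism, we may assume that $\iota$ agrees with the coordinate chart near the origin.

Fix a rational $s\in(0,1)$ and a rational strictly concave $\psi_0$. Put $\psi=s\varphi_\ba+\eta\psi_0$, with $\eta>0$ rational and so small that $\psi(v)<\varphi_\ba(v)$ for all inner rays $v$. For $0<t\le1$, the polyhedron
\[
\Delta_t=\{\mu\in\R^n_{\ge0}:\langle v,\mu\rangle\ge t\psi(v)\text{ for all inner }v\}
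\]
is Delzant with normal fan $\Sigma$. Since $\langle v,\mu\rangle\ge\varphi_\ba(v)\sum\mu_i/a_i$, it agrees with the orthant near the region $\sum\mu_i/a_i\ge1$. We can therefore perform the corresponding symplectic cuts inside $\iota(E(\ba))$. This gives a smooth family of closed symplectic manifolds $Y_t$.

Choose a torus invariant form $\kappa$ on $Y_\Sigma$ representing $-E_\psi$ that is K\"ahler near the exceptional locus and supported over a small ball around $o$. For small $t$, the form $\pi^*\omega+t\kappa$ is K\"ahler. Over that ball its moment image is the corresponding part of $\Delta_t$. Matching action-angle coordinates identifies $(Y_\Sigma,\pi^*\omega+t\kappa)$ with $Y_t$. Trivializing the family, we obtain symplectic forms $\omega_t$ on $Y_\Sigma$ for $0<t\le1$ that are K\"ahler for small $t$.

The group $H_2(Y_\Sigma;\Q)$ is spanned by cycles that avoid the ellipsoid and by invariant exceptional curves. The areas of the former are constant in $t$. The areas of the latter are edge lengths of $\Delta_t$, which are linear in $t$. Hence $[\omega_t]=\lambda\pi^*A-tE_\psi$ for all $t$.

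Since $\GW(\xi)\neq0$, the form $\omega_1$ is positive on $\xi$. That is, $\lambda\,\pi^*A\cdot\xi>E_\psi\cdot\xi$. Let $\eta\to0$, $s\to1$ and $\lambda\to c_Y(\ba)$.
\end{proof}

\section{Lifting obstructions from surface sections}\label{sec:lift}
We now prove the main technical result and deduce the Lefschetz principle. Throughout this section $S\subset Y$ is a surface section of degrees $d_3,\dots,d_n$, with coordinates $w_1,w_2$ at a point $o\in S$.

\subsection{The lifting theorem}
Fix a rational $a>0$ and a planar admissible fan $\Sigma_0$ adapted to $(1,a)$. Put $\rho=\rho_S(1,a)$. Tight curves are taken on $S$, for the weights $(1,a)$.

\begin{definition}\label{def:ext}
A tight curve $C$ is \emph{extremal} if the following hold.
\begin{itemize}
\item Every tight curve $Z$ has $A\cdot Z\ge A\cdot C$.
\item If $Z$ is tight, $A\cdot Z=A\cdot C$, and $\theta(Z)\ge\theta(C)$ in both coordinates, then $\wt Z$ is a $(-1)$-curve and $n_v(Z)=n_v(C)$ for all $v$.
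\end{itemize}
\end{definition}

\noindent The second condition applies to $Z=C$, so $\wt C$ is itself a $(-1)$-curve.

\begin{thm}\label{thm:lift}
Let $C$ be an extremal tight curve, and let $0<b_i<\rho/d_i$ for $i=3,\dots,n$. Suppose that for each $i$, and each inner ray $v=(p,q)$ with $n_v(C)>0$, we are given an integer $k_i(v)\ge\min\{p,q\}$, such that
\begin{equation}\label{eq:index}
\sum_vn_v(C)\,k_i(v)=d_i\,(A\cdot C)+1
\end{equation}
and
\begin{equation}\label{eq:action}
b_i\,k_i(v)\ge\min\{p,qa\}.
\end{equation}
Then $c_Y(1,a,b_3,\dots,b_n)\ge\rho$.
\end{thm}

\begin{proof}
By monotonicity we may lower each $b_i$ to the least value allowed by \eqref{eq:action}. So we may assume that $\ba=(1,a,b_3,\dots,b_n)$ is rational. Extend $w_1,w_2$ to $Y$, and let $w_i$ be a local equation of $H_i$ for $i\ge3$.

\vspace{3pt}

\emph{Step 1: the blowup.} For inner rays with $n_v(C)=0$, choose $k_i(v)\ge\min\{p,q\}$ so large that \eqref{eq:action} holds. The inner rays of $\Sigma_0$ adjacent to $e_1$ and $e_2$ have the form $(N,1)$ and $(1,N')$. For a large integer $M$, put
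\[
\ba'=(1,N,M,\dots,M),\qquad\ba''=(N',1,M,\dots,M).
\]
Apply Lem.~\ref{lem:fan} to $\mathcal W=\{\ba,\ba',\ba''\}$, and let $\pi\colon Y_\Sigma\to Y$ be the resulting blowup.

By \eqref{eq:cones}, the strict transform $\wt S$ is $S_{\Sigma_0}$, and it is the transverse intersection of the strict transforms $\wt H_i$. The divisor $D_{\hat v}$ restricts to $D_v$ on $\wt S$, and all other exceptional divisors miss $\wt S$. The coefficient of $D_{\hat v}$ in $\pi^*H_i$ is $k_i(v)$. Also $\varphi_{\ba'}(\hat v)=p$ and $\varphi_{\ba''}(\hat v)=q$ for each inner ray $v=(p,q)$. Hence every curve $Z\subset S$ satisfies
\begin{equation}\label{eq:numbers}
\wt H_i\cdot\wt Z=d_i\,(A\cdot Z)-\sum_vn_v(Z)k_i(v),\qquad
(F_{\ba'}\cdot\wt Z,\ F_{\ba''}\cdot\wt Z)=\theta(Z).
\end{equation}

\vspace{3pt}

\emph{Step 2: rigid spheres.} Call a curve $Z\subset S$ a \emph{twin} of $C$ if $\wt Z$ is a $(-1)$-curve on $\wt S$, $A\cdot Z=A\cdot C$, and $n_v(Z)=n_v(C)$ for all $v$. For a twin, \eqref{eq:index} and \eqref{eq:numbers} give $\wt H_i\cdot\wt Z=-1$. The normal bundle of $\wt Z$ in $Y_\Sigma$ is then an extension of $\mO(-1)^{n-2}$ by $\mO(-1)$, so it is $\mO(-1)^{n-1}$. In particular, the class $\xi=[\wt C]$ has $c_1(\xi)=3-n$.

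\vspace{3pt}

\emph{Step 3: a nef class.} Put $L=\rho\,\pi^*A-F_\ba$. By \eqref{eq:concave}, $L$ is nonnegative on contracted curves. If $Z\subset S$, then $m_\ba(Z)=m_{(1,a)}(Z)$. So $L\cdot\wt Z\ge0$, with equality exactly when $Z$ is tight. If $Z\not\subset S$, choose $i$ with $Z\not\subset H_i$. Then
\[
m_\ba(Z)\le b_i\,(H_i\cdot Z)=b_id_i\,(A\cdot Z)<\rho\,(A\cdot Z),
\]
so $L\cdot\wt Z>0$. Thus $L$ is nef and $L\cdot\xi=0$. Every curve of $L$-degree zero is either contracted by $\pi$ or is the strict transform of a tight curve.

\vspace{3pt}

\emph{Step 4: the stable maps.} Let $\Gamma$ be the image cycle of a genus zero stable map of class $\xi$. Each component of $\Gamma$ has $L$-degree zero. The components not contracted by $\pi$ therefore come from tight curves, and their total $A$-degree is $A\cdot C$. By the first condition in Def.~\ref{def:ext},
\[
\Gamma=\wt Z+\Gamma_0,
\]
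where $Z$ is a single tight curve with $A\cdot Z=A\cdot C$, and $\Gamma_0$ is an effective cycle contracted by $\pi$.

Intersect this equation with $F_{\ba'}$ and $F_{\ba''}$. By \eqref{eq:concave} and \eqref{eq:numbers} we get $\theta(Z)\ge\theta(C)$. By the second condition in Def.~\ref{def:ext}, $Z$ is a twin of $C$. So $\wt Z$ and $\wt C$ have the same intersection with every exceptional divisor, and $\Gamma_0$ has intersection zero with all of them. Some combination of these divisors is $\pi$-ample, so $\Gamma_0=0$.

The stable map thus has a single nonconstant component, which maps isomorphically onto $\wt Z$. It has no constant components, since its domain is a tree without marked points.

\vspace{3pt}

By Steps 2 and 4, every stable map of class $\xi$ is an embedded sphere with normal bundle $\mO(-1)^{n-1}$, and $\wt C$ is one of them. Hence $\GW(\xi)\ge1$. Since $F_\ba\cdot\xi=\rho\,(\pi^*A\cdot\xi)$, Prop.~\ref{prop:gw} gives $c_Y(\ba)\ge\rho$.
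\end{proof}

\subsection{The Lefschetz principle}\label{sec:lef}

\begin{proof}[Proof of Thm.~\ref{thm:lef}]
Take $o$ to be the node of the anticanonical curve, with coordinates along its two branches. Choose $\Sigma_0$ adapted to $(1,a)$. By Prop.~\ref{prop:nef} we have $\rho=\rho_S(1,a)\ge\lambda$, so Lem.~\ref{lem:node} applies.

Among the tight curves of least degree $d$, choose $C$ so that $\theta(C)=(p,q)$ has the largest sum $p+q$. A tight curve $Z$ of degree $d$ with $\theta(Z)\ge\theta(C)$ must have $\theta(Z)=\theta(C)$. Since $\sum_vn_v(Z)=1$, this determines all the numbers $n_v(Z)$. Hence $C$ is extremal.

The $(-1)$-curve $\wt C$ is the only effective cycle in its class on $S_{\Sigma_0}$, so its class has Gromov--Witten invariant $1$. Prop.~\ref{prop:gw}, applied to $S$, gives $\lambda\ge\rho$. Thus
\[
\lambda=\rho=\min\{p,qa\}/d .
\]

Put $k_i=d_id+1$. By the Hodge index theorem,
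\begin{equation}\label{eq:hodge}
pq=C^2+1\le d^2/V+1 .
\end{equation}
As $V\ge1$, this gives $\min\{p,q\}\le d+1\le k_i$. The numbers $b_i=\lambda d/k_i$ are less than $\lambda/d_i$ and satisfy \eqref{eq:action}. By Thm.~\ref{thm:lift}, we have $c_Y\ge\lambda$ when every $b_i$ is at the lower end of the stated range.

Applying Prop.~\ref{prop:susp}(a) to the successive intersections of the $H_i$ gives
\begin{equation}\label{eq:upper}
c_Y\big(1,a,f_S(a)/d_3,\dots,f_S(a)/d_n\big)\le f_S(a).
\end{equation}
This holds for every $a$. Monotonicity now finishes the proof.
\end{proof}

\section{Examples and applications}\label{sec:app}
It remains to check that the obstructions of \S\ref{sec:lift} apply when the extra axes are as short as in Thm.~\ref{thm:ball} and Thm.~\ref{thm:fano}.

\subsection{Quadrics and del Pezzo manifolds}\label{sec:fano}

\begin{proof}[Proof of Thm.~\ref{thm:fano}]
In each row of the table, $-K_S=jA|_S$ for an integer $j\ge\max_id_i$. Thus $P=jV$ and $K_S^2=j^2V$. The number $a_0$ is the larger root of $a+1/a+2=K_S^2$.

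We first check that $S$ contains a nodal irreducible anticanonical curve. The divisor $-K_S$ is very ample, so we can choose a Lefschetz pencil in $|-K_S|$. Blowing up its base points gives a genus one fibration with Euler characteristic $12$, so some member has exactly one node. This member is irreducible. Otherwise it would consist of two smooth curves meeting once, whereas adjunction shows that their intersection number is even.

Write $\sigma=\sigma(a)$, and let $\Phi(a)$ be the left side of the formula in the theorem. Since $\sigma\le f_S(a)$, the bound \eqref{eq:upper} gives $\Phi(a)\le f_S(a)$. Since $V=d_3\cdots d_n\,A^n$, the volume bound \eqref{eq:vol} gives $\Phi(a)\ge\sigma$. By continuity, it is enough to prove $\Phi(a)\ge f_S(a)$ for rational $a\in[1,a_0)$ with $f_S(a)>\sigma$.

For such $a$ we have $\sigma>(1+a)/P$, so Thm.~\ref{thm:lef} applies. We must show that
\[
\frac{\sigma}{d_i}\ge\frac{\min\{p,qa\}}{d_id+1}.
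\]
We have $\min\{p,qa\}\le\sqrt{pqa}$ and $jd=p+q$. So it suffices to prove
\begin{equation}\label{eq:check}
pq\,K_S^2\le(p+q+j/d_i)^2 .
\end{equation}
By \eqref{eq:hodge}, the left side is at most $(p+q)^2+K_S^2$. In the first row of the table $j/d_i=3$ and $K_S^2=9$, so \eqref{eq:check} holds. In the other rows $j/d_i\ge1$ and $K_S^2\le8$, so \eqref{eq:check} holds when $p+q\ge4$. When $p+q=2$ or $3$ it follows from $8\le3^2$ and $16\le4^2$.

Finally, $S$ is a monotone del Pezzo surface of degree at least five. For these surfaces, $f_S$ has infinitely many corners in $[1,a_0)$, accumulating at $a_0$ \cite{MSch,FM,CGHMP}.
\end{proof}

\subsection{Balls and projective spaces}\label{sec:ball}
Beyond $\tau^4$ the obstructions come from plane curves with several branches at $o$. They are listed in Table~\ref{tab}. The first column gives the degree $d$ and the multiplicities at successive infinitely near points, with exponents denoting repetition. The second column describes the same singularity by the order vectors of its branches.

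\begin{table}[h]
\caption{The obstructions beyond the Fibonacci staircase}\label{tab}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
class & branches $(p,q)$ & $\sum\lceil\sqrt{pq}\,\rceil$\\ \hline
$(3;2,1^6)$ & $(1,1),(7,1)$ & $1+3=4$\\
$(24;9^7,2,1^6)$ & $(7,1),(50,7),(8,1)$ & $3+19+3=25$\\
$(40;15^7,2^6,1^2)$ & $(7,1),(7,1),(93,13)$ & $3+3+35=41$\\
$(16;6^7,1^5)$ & $(7,1),(36,5)$ & $3+14=17$\\
$(35;13^7,4,3^3)$ & $(29,4),(29,4),(29,4),(8,1)$ & $11+11+11+3=36$\\
$(8;3^7,1^2)$ & $(7,1),(15,2)$ & $3+6=9$\\
$(6;3,2^7)$ & $(1,1),(8,1),(8,1)$ & $1+3+3=7$\\ \hline
$(48;18^7,3,2^7)$ & $(7,1),(57,8),(57,8),(8,1)$ & $3+22+22+3=50$\\
$(64;24^7,3^7,1^2)$ & $(7,1),(7,1),(107,15),(50,7)$ & $3+3+41+19=66$
\end{tabular}
\end{table}

We use two published results about this table.
\begin{itemize}
\item (McDuff--Schlenk \cite[Thm.~1.1.2 and \S5.2]{MSch}.) For $a\ge\tau^4$ we have $f(a)=\sqrt a$ except on nine open intervals, one for each row. On each of them
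\begin{equation}\label{eq:ms}
f(a)=\frac1d\sum\min\{p,qa\}>\sqrt a,
\end{equation}
where the sum runs over the branches in that row. The intervals for the last two rows lie within $10^{-4}$ of $\frac{57}8$ and $\frac{107}{15}$.
\item (Dumnicki--Harbourne--K\"uronya--Ro\'e--Szemberg \cite[\S5]{DHKRS}.) For each of the first seven rows, there are local coordinates at a point of $\pr^2$ and an irreducible curve of degree $d$ whose branches at that point have the listed order vectors.
\end{itemize}
The second result is elementary for the first row. Take a nodal cubic with branches $x=0$ and $x=y$, and use the coordinates $(x-y^7,y)$. The other six rows are needed only for $\frac{64}{9}<a<\frac{289}{36}$.

\begin{proof}[Proof of Thm.~\ref{thm:ball}]
The interior of $B^{2n}$ embeds in $\pr^n$, so $c_{\pr^n}\le c_{B^{2n}}$. By Prop.~\ref{prop:susp}(b),
\[
c_{B^{2n}}(1,a,f(a),\dots,f(a))\le f(a).
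\]
By monotonicity it remains to prove
\begin{equation}\label{eq:goal}
c_{\pr^n}(1,a,\sqrt a,\dots,\sqrt a)\ge f(a).
\end{equation}
For $a\le\tau^4$ this is the first case of Thm.~\ref{thm:fano}, because $f_{\pr^2}=f$ \cite{McD,CGHMP}. Where $f(a)=\sqrt a$ it is the volume bound. By continuity, we are left with rational $a$ in one of the first seven intervals.

Let $S\subset\pr^n$ be a plane, and let $C\subset S$ be the curve belonging to that interval. Write $m=m_{(1,a)}$, so that $m(C)=d\,f(a)$ by \eqref{eq:ms}. Two distinct branches with order vectors $(p,q)$ and $(p',q')$ have intersection multiplicity at least
\[
\min\{pq',p'q\}\ge\frac{\min\{p,qa\}\cdot\min\{p',q'a\}}{a}.
\]
For a plane curve $Z\ne C$, B\'ezout's theorem therefore gives $d\deg Z\ge m(C)\,m(Z)/a$. Hence
\[
m(Z)\le\frac{a}{f(a)}\deg Z<f(a)\deg Z .
\]
So $\rho_S(1,a)=f(a)$, and $C$ is the only tight curve.

Choose $\Sigma_0$ adapted to $(1,a)$ and containing the order vectors of the branches of $C$ as rays. These vectors are primitive, so $n_v(C)$ is the number of branches with order vector $v$. From the table,
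\[
\wt C^2=d^2-\sum\min\{pq',p'q\}=-1,\qquad
K_{S_{\Sigma_0}}\cdot\wt C=-3d+\sum(p+q-1)=-1 .
\]
The first sum runs over all ordered pairs of branches, including equal ones, and the second over branches. Thus $\wt C$ is a $(-1)$-curve, and $C$ is extremal.

Put $k_i(v)=\lceil\sqrt{pq}\,\rceil\ge\min\{p,q\}$ and $b_i=\sqrt a<f(a)$. In the first seven rows the last column of Table~\ref{tab} equals $d+1$, which is condition \eqref{eq:index}. Condition \eqref{eq:action} holds because
\[
b_i\,k_i(v)\ge\sqrt{pqa}\ge\min\{p,qa\}.
\]
Thm.~\ref{thm:lift} now gives \eqref{eq:goal}.
\end{proof}

\end{document}
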